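# Multiple SLE with many slits, arbitrary link patterns and harmonic maps to trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\eta_1,\dots,\eta_N$ be a multiple $\mathrm{SLE}_\kappa$, $0<\kappa\le4$, which joins $2N$ points of the unit circle according to a link pattern. The limit $N\to\infty$ has been studied for curves with a common target, where it is governed by the complex Burgers equation.

Here we determine the limit for arbitrary link patterns. The curves follow the level sets of a harmonic map from the disk to a tree, and this map does not depend on $\kappa$. The error bound is uniform in the pattern and in the marked points.

The proof rests on an inequality for the drift of the driving functions. We obtain it by growing two slits in turn and reading the boundary derivative at the resting tip as a survival probability.

## 1 Introduction and results

### 1.1 The main results

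**Multiple SLE and its dual tree**

Write $\mathbb D$ for the unit disk and $\mathbb H$ for the upper half-plane. Let $x_1,\dots,x_{2N}\in\partial\mathbb D$ be distinct and in counterclockwise order. A *link pattern* $\mathcal L$ is a non-crossing partition of these points into pairs, called *links*.

Fix $\kappa\in(0,4]$. There is exactly one law on families of disjoint crosscuts realizing $\mathcal L$ such that each curve, given the others, is a chordal $\mathrm{SLE}_\kappa$ in the component available to it [KL, PWu, BPW]. This is *multiple $\mathrm{SLE}_\kappa$*.

The curves divide $\mathbb D$ into $N+1$ *faces*. The *dual tree* $(T,d)$ has a vertex for each face and an edge of length one for each curve. It depends only on $\mathcal L$. Let $\Delta\le N$ be its diameter and $T_0$ the set of its vertices and edge midpoints. Define $H:\overline{\mathbb D}\to T_0$ by sending each face, with its arcs of $\partial\mathbb D$, to its vertex, and each closed curve to the midpoint of its edge. Put
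$$n(z,w):=d(H(z),H(w)).$$
For points off the curves, this is the number of curves separating $z$ from $w$. On $\partial\mathbb D$ it is deterministic.

**The limit of many slits**

The limit $N\to\infty$ was first studied by del Monaco and Schleißinger [dMS], and further in [dMHS, HK, HS, CLM]. In these papers all curves run to one point. The driving functions then solve an explicit equation of Dyson type, and the results concern the Loewner chain.

For a general link pattern the drift is the logarithmic derivative of a pure partition function, for which there is no product formula. As far as we know, the following problem has remained open.

*Does multiple SLE with an arbitrary link pattern have a limit shape as $N\to\infty$, and what is it?*

Let $(X,d_X)$ be a compact real tree. We call a continuous map $F:\overline{\mathbb D}\to X$ *harmonic* if $\operatorname{dist}(F,X')$ is subharmonic in $\mathbb D$ for every nonempty closed connected $X'\subset X$.

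**Theorem A** ([KS, Se, Fu]). *Every continuous map $\partial\mathbb D\to X$ has a unique harmonic extension.*

For Lipschitz data the extension is the energy minimizer. The distance between two harmonic maps is subharmonic, which gives uniqueness and, by approximation, the case of continuous data. A nonconstant harmonic map is constant along the vertical trajectories of a holomorphic quadratic differential, its Hopf differential [Wo].

A continuous $f:[0,2\pi]\to[0,\infty)$ with $f(0)=f(2\pi)=0$ codes a compact real tree $X_f$. It is the quotient of $\partial\mathbb D$ by the pseudometric
$$d_f(e^{is},e^{it})=f(s)+f(t)-2\min_{[s,t]}f,\qquad s\le t. \tag{1.1}$$
Let $F_f$ be the harmonic extension of the quotient map, and set $D_N:=\{|z|\le1-1/N\}\cup\partial\mathbb D$.

**Theorem 1.** *For each $N$ choose $\kappa\in(0,4]$, $2N$ marked points different from $1$, and a link pattern. Let $f_N(t):=n(1,e^{it})$ be the associated Dyck path. Suppose that $f_N/a_N$ converges uniformly to a continuous function $f$, where $a_N/\log N\to\infty$. Then, in probability,*
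$$\sup_{z,w\in D_N}\Big|\frac{n(z,w)}{a_N}-d_f\big(F_f(z),F_f(w)\big)\Big|\to0 .$$

Taking $w=x_k$, we see that the curve from $x_k$ follows the level set of $F_f$ through $x_k$. Theorem 1 is a consequence of an estimate for fixed $N$.

**Theorem 2.** *There is an absolute constant $C$ such that the following holds for all $\kappa\in(0,4]$, $N\ge2$, marked points and link patterns. Let $F:\overline{\mathbb D}\to X$ be harmonic, with*
$$|n(z,w)-d_X(F(z),F(w))|\le\varepsilon\qquad\text{for }z,w\in\partial\mathbb D,$$
*and put $Q:=\varepsilon+\log N$. Then, with probability at least $1-N^{-10}$,*
$$|n(z,w)-d_X(F(z),F(w))|\le C\big(\Delta^{2/3}Q^{1/3}+Q\big)\qquad\text{for all }z,w\in D_N .$$

One may always take $X=T$ and $\varepsilon=1$, by interpolating $H|_{\partial\mathbb D}$ continuously. For parallel curves we have a better bound.

**Theorem 3.** *Suppose that $N\ge2$ and that $T$ is a path with an end $p$. Let $U$ be the Poisson integral of $d(H,p)|_{\partial\mathbb D}$. With probability at least $1-N^{-10}$,*
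$$|d(H(z),p)-U(z)|\le C\log N\qquad\text{for }|z|\le1-1/N,$$
*where $C$ is absolute.*

*Remark 1.* For parallel curves with $\kappa=4$, and for curves with a common target, the harmonic function is explained by exact couplings with the Gaussian free field [SS, Du, MS]. We use the observable from these papers, but no coupling. We do not claim that the exponent $2/3$ is optimal, and we do not treat $\kappa>4$.

### 1.2 Organization of the paper

All three theorems derive from one inequality, which we state in $\mathbb H$. Let $x_1<\dots<x_{2N}$ and $h:=(6-\kappa)/(2\kappa)$. We use the following known properties.

**Theorem B** ([KL, PWu, BPW]). *Multiple $\mathrm{SLE}_\kappa$ is invariant under conformal maps and reflections. There are smooth functions $Z_{\mathcal L}(x)>0$, with $Z_\emptyset=1$, such that:*

*(a) For every $i$,*
$$\Big[\frac\kappa2\partial_i^2+\sum_{k\ne i}\Big(\frac{2\,\partial_k}{x_k-x_i}-\frac{2h}{(x_k-x_i)^2}\Big)\Big]Z_{\mathcal L}=0 .$$
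*Moreover $Z_{\mathcal L}(x)=\prod_k\varphi'(x_k)^h\,Z_{\mathcal L}(\varphi(x))$ for automorphisms $\varphi$ of $\mathbb H$ preserving the order of the points. With a conformal $\varphi:D\to\mathbb H$, the right side defines $Z_{\mathcal L}(D;x)$.*

*(b) $Z_{\mathcal L}\le\prod_{\{k,l\}\in\mathcal L}|x_k-x_l|^{-2h}$, with equality for $N=1$. If $\{i,i+1\}\in\mathcal L$, then*
$$(x_{i+1}-x_i)^{2h}Z_{\mathcal L}\to Z_{\mathcal L\setminus\{\{i,i+1\}\}}\qquad\text{as }x_i,x_{i+1}\to\xi\in(x_{i-1},x_{i+2}).$$

*(c) Let $\mathcal L'\subset\mathcal L$. Given the curves of $\mathcal L'$, the other curves form independent multiple SLEs in the complementary components $D$, with the induced patterns $\mathcal L_D$. The curves of $\mathcal L'$ have the density $Z_{\mathcal L'}Z_{\mathcal L}^{-1}\prod_DZ_{\mathcal L_D}(D)$ with respect to multiple SLE with pattern $\mathcal L'$.*

*(d) Let $(g_t)_{t<t_*}$ be the Loewner chain of the curve from $x_i$, up to its completion. Write $\dot g_t=2/(g_t-x_i(t))$, and $x_k(t)=g_t(x_k)$ for $k\ne i$. Then*
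$$dx_i(t)=\sqrt\kappa\,dB_t+\kappa\,\partial_i\log Z_{\mathcal L}(x(t))\,dt .$$
*Given the past at a stopping time $t<t_*$, the image under $g_t$ of the remaining configuration is a multiple SLE with marked points $x(t)$.*

Put $\sigma_k=1$ if $x_k$ is the left endpoint of its link, and $\sigma_k=-1$ otherwise.

**Theorem 4.** *For every $\kappa\in(0,4]$, every link pattern and every left endpoint $x_j$,*
$$\delta_j(x):=\kappa\,\partial_j\log Z_{\mathcal L}(x)-\sum_{k\ne j}\frac{2\sigma_k}{x_j-x_k}\ \ge\ 0. \tag{$\star$}$$

The setting of the proof resembles that of Böhm and Schleißinger [BS]. They freeze one slit while another grows, and they measure the interaction by the boundary derivative $\alpha\in(0,1]$ of the map that removes the other slit. This factor also occurs in [LSW].

We place a marker on the frozen slit and let it stay there with probability $\alpha$. When it jumps, the two slits exchange their roles. The value of $\delta$ at the marker turns out to be a local martingale, which allows an induction on $N$. The marker resembles the random walk representation for log-gases in [EY]. The last step in the proof of Theorem 2 is an approximate version of the comparison of martingales on trees, see [Pi].

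Section 2 deduces Theorem 1 and gives applications. Theorem 4 is proved in Section 3, and Theorems 2 and 3 in Section 4. Two auxiliary lemmas are proved in the appendix.

## 2 Applications and examples

*Proof of Theorem 1.* On $\partial\mathbb D$, the function $n$ is given by (1.1) with $f_N$ in place of $f$. Apply Theorem 2 to $X_f$ with the metric $a_Nd_f$. Then $\varepsilon\le4\|f_N-a_Nf\|_\infty=o(a_N)$ and $\Delta=O(a_N)$, so the error is $o(a_N)$. ∎

*Example 1.* Take $m\ge2$ bundles of $N/m$ nested curves, placed side by side so that $f(t)=|\sin(mt/2)|$ and $a_N=N/m$. Then $X_f$ is a star with $m$ legs. The map $F_f$ sends each of $m$ sectors to its own leg, at distance $|\operatorname{Im}z^{m/2}|$ from the center. Indeed, away from $0$ this is locally a harmonic function with values in a segment, and $0$ is removable for continuous subharmonic functions. So the curves follow the horizontal trajectories of $z^{m-2}dz^2$. ★

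Since Theorem 2 involves $\Delta$ rather than $N$, it also covers typical link patterns, whose diameter is of order $\sqrt N$.

**Corollary 5.** *Let the marked points be equally spaced and let $\mathcal L$ be uniformly distributed. Then $n/\sqrt{2N}$ converges in law, locally uniformly on $\mathbb D^2$, to $d_f(F_f(z),F_f(w))$, where $f(2\pi\,\cdot)$ is a standard Brownian excursion.*

Thus the limit is a harmonic map to the Brownian continuum random tree.

*Proof.* A uniform Dyck path, divided by $\sqrt{2N}$, converges in law to the excursion [Ka]. Choose a coupling with almost sure convergence and apply Theorem 1 conditionally on the patterns. ∎

For every link pattern there is a unique *geodesic multichord*, in which each curve is a hyperbolic geodesic in the complement of the others. In $\mathbb H$ it is the real locus of a real rational function with critical points $x_1,\dots,x_{2N}$. Multiple $\mathrm{SLE}_\kappa$ converges to it in probability, in the Hausdorff metric, as $\kappa\to0$. For these facts see [PWa].

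**Corollary 6.** *Theorems 1 and 2 hold deterministically for geodesic multichords.*

*Proof.* Join a point $z$ off the multichord to $\partial\mathbb D$ by a path in its face. As $\kappa\to0$, the SLE curves avoid this path with probability tending to one, so $H(z)$ converges in probability. The constant in Theorem 2 does not depend on $\kappa$, so the estimate passes to the limit. For points on the multichord we add $1$ to the error. ∎

## 3 Proof of Theorem 4

Put $\nu:=4/\kappa-1\ge0$ and
$$A(x):=\prod_{k<l}(x_l-x_k)^{\sigma_k\sigma_l},\qquad R=R_{\mathcal L}:=\frac{Z_{\mathcal L}}{A^{2/\kappa}},\qquad c_i:=\sum_{k\ne i}\frac{2\sigma_k}{x_i-x_k}.$$
For a left endpoint we have $\delta_j=\kappa\,\partial_jR/R$. So $(\star)$ says that $R$ is nondecreasing in each left endpoint.

Let $\sigma_i=1$ and $r_k=x_k-x_i$. Apply the operator in Theorem B(a) to $A^{2/\kappa}$. The terms with two different indices cancel, because
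$$\frac1{r_k(r_k-r_l)}+\frac1{r_l(r_l-r_k)}=-\frac1{r_kr_l}.$$
What remains is $A^{2/\kappa}\sum_{k\neq i}\nu(\sigma_k-1)r_k^{-2}$. Hence
$$\frac\kappa2\partial_i^2R+c_i\,\partial_iR+\sum_{k\ne i}\frac{2\,\partial_kR}{x_k-x_i}=V_iR,\qquad V_i:=\sum_{\sigma_k=-1}\frac{2\nu}{(x_k-x_i)^2}. \tag{3.1}$$
Note that $V_i$ does not depend on the other left endpoints.

The image of a boundary arc under the hydrodynamically normalized map of a hull has length $\lim_{y\to\infty}\pi y\,\omega(iy)$, where $\omega$ is the harmonic measure of the arc [La, Chapter 3]. This has two consequences.

* **(F1)** The image of a real interval becomes shorter as the hull grows. Its length is positive as long as the interval borders on the unbounded component.
* **(F2)** Suppose the part of a crosscut that is not yet grown lies within distance $r$ of its endpoint. Then every boundary arc enclosed by the crosscut has an image of length at most $Cr$, since a Brownian path must cross that part to reach the arc.

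**Lemma 7.** *Let $x_I\ne x_J$ be left endpoints. Grow the curve from $x_I$ and put*
$$\alpha(t):=g_t'(x_J)=\exp\Big(-\int_0^t\frac{2\,ds}{(x_J(s)-x_I(s))^2}\Big).$$
*For a pair of functions $f=(f_I,f_J)$ let*
$$[f]_t:=\alpha(t)f_J(x(t))+\int_0^tf_I(x(s))\,(-d\alpha(s)).$$
*(a) $[\delta]_t$ is a local martingale on $[0,t_*)$.*

*(b) If $k\notin\{I,J\}$ and $f_l=1/(x_l-x_k)$, then $[f]_t$ is constant, for every driving function.*

*Proof.* Let $\mathcal A$ be the operator on the left of (3.1) minus $V_I$, with $i=I$. By Theorem B(d), the generator of $x(t)$ is $\mathcal Gf=R^{-1}\mathcal A(Rf)$. Differentiating (3.1) in $x_J$ gives
$$\mathcal A(\partial_JR)=\frac{2(\partial_JR-\partial_IR)}{(x_J-x_I)^2},\qquad\text{that is,}\qquad\mathcal G\delta_J=\frac{2(\delta_J-\delta_I)}{(x_J-x_I)^2}.$$
Since $\dot\alpha=-2\alpha/(x_J-x_I)^2$, this proves (a). For (b), the Loewner equation gives
$$\frac d{dt}\,\frac{\alpha}{x_J-x_k}=\frac{2\alpha}{(x_J-x_k)(x_J-x_I)}\Big(\frac1{x_k-x_I}-\frac1{x_J-x_I}\Big)=\frac{\dot\alpha}{x_I-x_k}.\qquad∎$$

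A link $\{i,i+1\}$ will be called *short*. When its curve is completed, (F1) and (F2) show that $x_i(t)$ and $x_{i+1}(t)$ tend to a common limit, while all other gaps have positive limits. The next lemma is proved in the appendix.

**Lemma 8.** *Let $N\ge2$ and let $\mathcal L'$ arise from $\mathcal L$ by deleting the short link $\{i,i+1\}$. As $x_i,x_{i+1}\to\xi$, we have $(x_{i+1}-x_i)^\nu R_{\mathcal L}\to R_{\mathcal L'}$ in $C^1_{\rm loc}$ with respect to the remaining variables.*

A *block* consists of two links occupying four consecutive marked points. They are either two short links side by side, or two nested links.

Every pattern with $N\ge2$ contains a block. To see this, take a link of maximal nesting depth, which is short. If it has a neighbor of the same depth under the same enclosing links, that neighbor is short too. Otherwise it is the only link inside the smallest link enclosing it.

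**Lemma 9.** *Let $x_J$ be a left endpoint in a block. Then*
$$\delta_J\ge-m_J,\qquad m_J(x):=\sum_{k\text{ outside the block}}\frac2{|x_J-x_k|}.$$

*Proof.* If the block is nested, let $\mathcal B$ be the block. Otherwise let $\mathcal B$ consist of the short link of $x_J$. Theorem B(c) gives
$$Z_{\mathcal L}=Z_{\mathcal L\setminus\mathcal B}\;\mathbf E_{\mathcal L\setminus\mathcal B}\big[Z_{\mathcal B}(D)\big], \tag{3.2}$$
where $D$ is the face adjacent to the points of $\mathcal B$. The law of $D$ does not depend on these points. We show that $Z_{\mathcal B}(D)/A_{\mathcal B}^{2/\kappa}$ is nondecreasing in $x_J$ for each $D$.

Let $\varphi:D\to\mathbb H$ be conformal and finite on the interval spanned by $\mathcal B$. On this interval put
$$q(s,t):=\log\frac{\varphi(s)-\varphi(t)}{s-t},\qquad\Pi(s,t):=\frac{\varphi'(s)\varphi'(t)}{(\varphi(s)-\varphi(t))^2}.$$
The boundary Poisson kernel $\Pi$ increases with the domain, so $\partial_s\partial_tq=\Pi-(s-t)^{-2}\le0$.

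Let $A_D:=A_{\mathcal B}(\varphi(x))\prod_k\varphi'(x_k)^{1/2}$, where indices run over the points of $\mathcal B$. Let $\chi(s)\ge0$ be the number of links of $\mathcal B$ enclosing $s$. Then
$$\log\frac{A_D}{A_{\mathcal B}}=\frac12\sum_{k,l}\sigma_k\sigma_l\,q(x_k,x_l)=\frac12\iint\chi(s)\chi(t)\,\partial_s\partial_tq\,ds\,dt .$$
Moving a left endpoint to the right decreases $\chi$. Hence $A_D/A_{\mathcal B}$ is nondecreasing in $x_J$. For a single link we have $A_D=\Pi^{1/2}$, so the same formula shows that $\Pi(s,t)$ is nondecreasing in $s$ for $s<t$.

For one link, $Z_{\mathcal B}(D)=A_D^{2/\kappa}\Pi^{\nu/2}$, and the claim follows. For two nested links on $x_1<x_2<x_3<x_4$ it is known [PWu] that
$$Z_{\mathcal B}=\mathrm{const}\cdot\big((x_4-x_1)(x_3-x_2)\big)^{-2h}\,y^{2/\kappa}\,{}_2F_1\big(\tfrac4\kappa,1-\tfrac4\kappa;\tfrac8\kappa;y\big),\qquad y=\frac{(x_2-x_1)(x_4-x_3)}{(x_3-x_1)(x_4-x_2)}.$$
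Write $\Pi_{kl}=\Pi(x_k,x_l)$. Euler's integral and covariance turn this into
$$Z_{\mathcal B}(D)=\mathrm{const}\cdot A_D^{2/\kappa}\int_0^1(t(1-t))^\nu\Big((1-t)\sqrt{\Pi_{14}\Pi_{23}}+t\sqrt{\Pi_{13}\Pi_{24}}\Big)^\nu dt .$$
The integrand is nondecreasing in $x_1$ and in $x_2$, so the claim holds again.

By (3.2), $\kappa\,\partial_J\log Z_{\mathcal L}$ is therefore at least the contribution of $\mathcal B$ to $c_J$. In the side by side case, the other link of the block, with endpoints $a<b$, contributes
$$\frac{2(a-b)}{(x_J-a)(x_J-b)}<0 .$$
The points outside the block contribute at most $m_J$. ∎

*Proof of Theorem 4.* For $N=1$ we have $\delta_1=(4-\kappa)/(x_2-x_1)\ge0$. Let $N\ge2$ and assume the theorem for $N-1$ links. Fix a block. In steps 1) to 3), $J$ denotes either of its two left endpoints and $I$ the other one.

**1)** In the notation of Lemma 7, define
$$(\mathcal Pf)_J(x):=\mathbf E\int_0^{t_*}f_I(x(t))\,(-d\alpha(t)).$$
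We claim that $\delta\ge\mathcal P\delta$.

A point outside the block lies on the same side of both tips. So Lemma 7(b) shows that $[m]_t$ is constant, and in particular $\mathcal Pm\le m$. By Lemma 9, $[\delta]_t\ge-m_J(x)$. Thus $[\delta]$ is a supermartingale bounded below. By Fatou's lemma it suffices to show that
$$\liminf_{t\uparrow t_*}\alpha(t)\,\delta_J(x(t))\ge0 .$$

If the link of $I$ is short, this follows from Lemma 8 and the induction hypothesis. Otherwise the growing curve encloses $x_J$. The maps $g_t$ extend univalently to a fixed disk around $x_J$, so (F2) and Koebe's distortion theorem give $\alpha(t)\to0$. By (F1), $m_J(x(t))$ stays bounded, and Lemma 9 gives the claim.

For the negative part of $\delta$ we conclude that
$$\delta^-\le\mathcal P^l\delta^-\le\mathcal P^lm\qquad\text{for all }l. \tag{3.3}$$

**2)** Sample the two curves of the block and put a marker on $J$. Grow the unmarked curve, using half the half-plane capacity of the whole hull as time. Let the marker jump to the growing curve at rate $2/(x_I(t)-x_J(t))^2$, and exchange the roles at each jump. The process ends when a curve is completed.

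Within each stage, $\alpha(t)$ is the probability that the marker has not yet jumped. So Theorem B(d) gives
$$(\mathcal P^lm)_J(x)=\mathbf E[m^{(l)}],$$
where $m^{(l)}$ is the value of $m$ at the marker just after the $l$-th jump. We set $m^{(l)}=0$ if there is no such jump.

Now condition on the two curves. We claim that the number of jumps is almost surely finite. The total time is bounded, so infinitely many jumps can occur only if the distance between the two driving points is not bounded below. For two links side by side, (F1) excludes this.

In the nested case let $x_k$ be the right endpoint of the inner link. It lies to the right of both tips. By Lemma 7(b), the values of $1/(x_k-x_{\rm marker})$ at successive jumps form a nonnegative supermartingale. They are therefore almost surely bounded.

Suppose there are infinitely many jumps. If the outer curve were exhausted in the limit, these values would be unbounded by (F2). So only a proper initial segment of the outer curve is used. Apply (F1) to this segment together with the filled inner curve, and to the interval between the two starting points. This bounds the distance of the driving points from below, and the claim follows.

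**3)** Given the curves, (F1) bounds all $m^{(l)}$ by one finite constant. By step 2), $\mathbf E[m^{(l)}\mid\text{curves}]\to0$. By Lemma 7(b), this conditional expectation is at most $m_J(x)$. Dominated convergence gives $\mathcal P^lm\to0$. Hence (3.3) proves $(\star)$ for both left endpoints of the block, at every configuration $x$.

**4)** Let $x_i$ be the left endpoint of a short link in the block, and let $x_j$ be any other left endpoint. Obtain $x'$ from $x$ by increasing $x_j$ without changing the order of the points. Grow the curve from $x_i$ under the law belonging to $x$, put $x_j'(t)=g_t(x_j')$, and let
$$Y_t:=R(x'(t))/R(x(t)).$$
Since $V_i$ does not depend on $x_j$, equation (3.1) shows that $Y_t$ has the drift
$$\kappa^{-1}\big(c_i(x(t))-c_i(x'(t))\big)\,\delta_i(x'(t))\,Y_t .$$
Here $\delta_i\ge0$ by step 3), and $c_i$ increases with $x_j$. So $Y$ is a positive supermartingale. By Lemma 8 and the induction hypothesis, its limit at $t_*$ is at least $1$. Hence $R(x')\ge R(x)$, which proves $(\star)$ for $j$. ∎

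## 4 Proof of Theorem 2 and Theorem 3

From now on all constants are absolute. We write $W$ for a planar Brownian motion, and $\mathbb P_z,\mathbb E_z$ for its law and expectation with the curves held fixed.

We use Beurling's estimate [La, Chapter 3]. If a curve comes within distance $r$ of $z$ and reaches distance $r'>r$, then $W$ travels from $z$ to distance $r'$ without meeting the curve with probability at most $C\sqrt{r/r'}$.

Consider a multiple SLE with at most $N$ curves, $N\ge2$, in a Jordan domain $G$, and fix a face $p$. A curve has *level* $k$ if it separates faces at distances $k-1$ and $k$ from $p$. We define two bounded harmonic functions.

* $U$ is harmonic in $G$, with boundary values $d(H,p)$.
* $U_k$ is harmonic in $G$ minus the curves of level $k$. It has the same values on $\partial G$, and the values $k-1$ and $k$ on the respective sides of these curves.

By the minimum principle,
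$$d(H(z),p)=k\ge1\quad\Longrightarrow\quad U_k(z)\ge k. \tag{4.1}$$
Moreover, let $r=\operatorname{dist}(z,\partial G)$ and $|\zeta-z|\le N^{-4}r$, with both points off the curves. Then
$$|U(\zeta)-U(z)|+|U_k(\zeta)-U_k(z)|\le C. \tag{4.2}$$
Indeed, both functions take values in $[0,N]$. The gradient estimate gives (4.2) for $U$, and also for $U_k$ unless a curve of level $k$ comes within $N^{-2}r$ of $z$. In that case Beurling's estimate shows that $U_k(z)$ and $U_k(\zeta)$ are both within $C$ of $k$.

The following lemma is proved in the appendix.

**Lemma 10.** *Take finitely many disjoint bounded crosscuts of $\mathbb H$, none enclosing another, and a point $\zeta$ off them. Grow them one after another, in any order and from either end. Let $t_\zeta$ be the time at which $\zeta$ is enclosed, or the final time if this does not happen. There is a number $\theta(\zeta)$, independent of the order and the directions, such that*
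$$\limsup_{t\uparrow t_\zeta}|\arg g_t'(\zeta)-\theta(\zeta)|\le8 .$$
*Here the argument is continuous in $t$ and vanishes at $t=0$.*

**Proposition 11.** *For all $z\in G$, $k\ge1$ and $y\ge0$,*
$$\mathbf P\big(U_k(z)\ge U(z)+y\big)\le C\exp(-cy^2/\log N).$$

*Proof.* Map $G$ onto $\mathbb H$ so that $z=i$ and $\infty$ lies in an open boundary arc of $p$. No curve of level $k$ encloses another one. Grow these curves one after another from their left endpoints. By Theorem B, each stage is the Loewner chain of a multiple SLE in the current unbounded component.

For $t<t_\zeta$ put
$$u_t(\zeta):=-\frac1\pi\sum_l\sigma_l\arg\big(g_t(\zeta)-x_l(t)\big),$$
where the sum runs over the marked points still present. This is the harmonic function in the current domain whose boundary values are the distances of the adjacent faces from $p$. By its representation through $W$, it is continuous across the stages and tends to $U_k(\zeta)$ as $t\uparrow t_\zeta$. Also $u_0=U$.

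Let $x_j(t)$ be the current driving point. Put
$$P_t(\zeta):=-\operatorname{Im}\frac1{g_t(\zeta)-x_j(t)}>0\qquad\text{for }t<t_\zeta,$$
and $P_t(\zeta):=0$ afterwards. Itô's formula gives
$$d\Big[\sum_l\sigma_l\log(g_t-x_l)+\Big(1-\frac\kappa4\Big)\log g_t'\Big]=-\frac{dx_j-c_j\,dt}{g_t-x_j}.$$
Taking imaginary parts,
$$\pi\,du_t=\Big(1-\frac\kappa4\Big)d\arg g_t'-P_t\big(\sqrt\kappa\,dB_t+\delta_j\,dt\big).$$
Let $M(\zeta):=-\sqrt\kappa\int P_t(\zeta)\,dB_t$. Theorem 4 and Lemma 10 yield
$$\pi(U_k-U)(\zeta)\le(1-\kappa/4)\,\theta(\zeta)+8+M(\zeta).$$

Now explore the same curves from their right endpoints. The reflection $\zeta\mapsto-\bar\zeta$ changes the sign of $\arg g_t'$. So we obtain the same inequality with $-\theta(\zeta)$ and with a second stochastic integral $\widetilde M(\zeta)$. Adding the two removes the winding term:
$$2\pi(U_k-U)(\zeta)\le16+M(\zeta)+\widetilde M(\zeta). \tag{4.3}$$

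Let $\mu$ be the normalized area measure on $\{|\zeta-i|\le N^{-4}\}$. The quantity $4\int P_t(\zeta)^2dt$ is the decrease of the logarithm of the conformal radius at $\zeta$. On the support of $\mu$ it is at most $C+\log^+(1/\operatorname{dist}(\zeta,\text{curves}))$.

By Theorem B(c), the law of each curve is absolutely continuous with respect to that of $\mathrm{SLE}_\kappa$, which locally has upper Minkowski dimension less than $2$ [RS]. So the last bound is almost surely $\mu$-integrable. The stochastic Fubini theorem [Pr, Chapter IV] gives
$$\int M\,d\mu=-\sqrt\kappa\int\Big(\int P_t\,d\mu\Big)dB_t .$$

For the Green function $\mathsf G(\zeta,\zeta')=\log|(\zeta-\bar\zeta')/(\zeta-\zeta')|$, the Loewner equation gives
$$\frac d{dt}\mathsf G(g_t(\zeta),g_t(\zeta'))=-4P_t(\zeta)P_t(\zeta').$$
So the stochastic integral above has quadratic variation at most
$$\frac\kappa4\iint\mathsf G\,d\mu\,d\mu\le C\log N .$$
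Therefore $\mathbf P(\int M\,d\mu\ge y)\le\exp(-cy^2/\log N)$, and the same holds for $\widetilde M$. It remains to integrate (4.3) against $\mu$ and use (4.2). ∎

We return to $\mathbb D$. For a subtree $S$ of the graph $T$, remove the curves of all edges leaving $S$, and let $G_S$ be the component containing the faces of $S$. It is a Jordan domain. Let $\tau_S$ be the exit time of $W$ from $G_S$.

Write $T(v,l)$ for the ball of integer radius $l$ about a vertex $v$. Let $\mathcal S$ be the family of subtrees obtained from such a ball by deleting at most one edge and keeping the component of the center. It has at most $(N+1)^3$ members. Put $r_0:=1-N^{-5}$.

**Lemma 12.** *There are $C_0$ and $N_0$ such that, for $N\ge N_0$ and every integer $K\ge C_0\log N$, the following holds with probability at least $1-N^{-10}$, simultaneously for all $|w|\le r_0$.*

*(a) There is a vertex $v$ with $d(H(w),v)\le2K$ such that, for all $p\in T_0$ and all $S\in\mathcal S$ containing $T(v,2K)$,*
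$$d(v,p)\le\mathbb E_w\,d(H(W_{\tau_S}),p)+2K .$$

*(b) For every vertex $p$ and integer $L\ge1$, with $U$ the Poisson integral of $d(H,p)|_{\partial\mathbb D}$,*
$$L\cdot\mathbb P_w\big(W\text{ meets }\{d(H,p)>L\}\text{ before leaving }\mathbb D\big)\le U(w)+2K .$$

*Proof.* **1)** Call $z\in\mathbb D$ *good* if it lies on no curve, if $U_k(z)\le U(z)+K$ for $G=\mathbb D$ and all $p$ and $k$, and if
$$d(H(z),p)\le\mathbb E_z\,d(H(W_{\tau_S}),p)+K \tag{4.4}$$
for all $p\in T_0$ and all $S\in\mathcal S$ with $z\in G_S$.

Given $G_S$, the curves inside it form a multiple SLE. For a vertex $p$ of $S$ we may thus apply Proposition 11 and (4.1) in $G_S$. For a vertex $p$ outside $S$, the function $d(\cdot,p)$ on $S$ is a constant plus the distance from the nearest vertex of $S$. Passing between vertices and midpoints costs at most $2$ in (4.4). A union bound shows that, for any fixed $a$ and sufficiently large $C_0$, each $z$ is good with probability at least $1-N^{-a}$.

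**2)** Let $z$ be good, $v:=H(z)$ and $\rho(l):=\operatorname{dist}(z,\partial G_{T(v,l)})$. We claim that $\rho(l)\ge c\rho(2l)$ for $l\ge2K$.

We may assume $\rho(l)<\rho(2l)$. Then the distance $\rho(l)$ is attained on the curve $\eta_e$ of an edge $e$ leaving $T(v,l)$. Apply (4.4) with $p$ the midpoint of $e$, and with $S$ obtained from $T(v,2l)$ by deleting $e$. The function $d(H,p)$ vanishes on $\eta_e$ and is at most $3l+1$ on $\partial G_S$. Beurling's estimate gives
$$l\le C(3l+1)\sqrt{\rho(l)/\rho(2l)}+K,$$
which proves the claim.

For $l\ge N$ we have $\rho(l)=1-|z|$. Iterating the claim at most $\log_2N$ times, we get
$$\rho(2K)\ge N^{-b}(1-|z|),$$
where $b>0$ is absolute and independent of $C_0$.

**3)** Fix an $N^{-b-9}$-net in $\{|z|\le r_0\}$ with at most $CN^{2b+18}$ points. Choose $C_0$ so that all of them are good with probability at least $1-N^{-10}$.

Given $w$, take a nearest net point $z$ and put $v=H(z)$. Then $|w-z|\le N^{-4}\rho(2K)$, so $d(H(w),v)\le2K$. The expectation in (4.4) is a harmonic function of the starting point in $G_S$, bounded by $N$. It changes by at most $1$ from $z$ to $w$. This proves (a).

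Off the curves, the left side of (b) is at most $U_{L+1}(w)$. So (b) follows there from (4.2), and everywhere by continuity. ∎

*Proof of Theorem 3.* The case $N<N_0$ is trivial. Otherwise apply Lemma 12(a) with $K=\lceil C_0\log N\rceil$ and $S=T$ to the two ends $p,p'$ of the path. Since $d(\cdot,p)+d(\cdot,p')=N$, the two inequalities give $|d(H,p)-U|\le4K$. ∎

*Proof of Theorem 2.* **1)** The function $\operatorname{dist}(F,F(\partial\mathbb D))$ is subharmonic and vanishes on $\partial\mathbb D$. So we may assume $X=F(\partial\mathbb D)$, and then $\operatorname{diam}X\le\Delta+\varepsilon$. Put
$$K:=\lceil C_0\log N+\varepsilon\rceil,\qquad L:=\lceil(K\Delta^2)^{1/3}\rceil,\qquad\lambda:=17K/L^2 .$$
The assertion is trivial if $N$ or $\Delta/K$ is bounded by an absolute constant. So we may assume that $N$ is large, $2K\le L$ and $17L\le\Delta$. Then
$$\lambda\Delta^2\le17L,\qquad\lambda\Delta\le1,\qquad K\Delta\le L^2 .$$
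Fix curves for which the conclusions of Lemma 12 hold.

For $y\in T_0$ choose $s\in\partial\mathbb D$ with $H(s)=y$, and put $\iota y:=F(s)$. The map $\iota$ changes distances by at most $\varepsilon$, and $d_X(\iota H,F)\le\varepsilon$ on $\partial\mathbb D$. In particular, every point of $X$ is within $\varepsilon$ of $\iota T_0$. It suffices to prove that $d_X(\iota H,F)\le CL$ for $|z|\le1-1/N$.

Fix a vertex $o$ and define
$$E:=\max\{d_X(\iota H,F),\,11L\},\qquad\ell:=d(H,o),\qquad\Psi:=E+\lambda\ell^2 .$$

**2)** Let $|w|\le r_0$, take $v$ from Lemma 12(a), and put $a:=d(v,o)$. Let $S$ be the component of $v$ among the vertices with $|d(\cdot,o)-a|\le L$.

If $u$ is the vertex of $[v,o]$ at distance $\min(a,L)$ from $v$, then $S$ is $T(u,L+\min(a,L))$ without the branch towards $o$. So $S\in\mathcal S$. It contains $T(v,L)$ and has diameter at most $4L$. With $\tau:=\tau_S$, we claim that
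$$\Psi(w)\le\mathbb E_w\Psi(W_\tau)+16K-17K\,\mathbb P_w(W_\tau\in\mathbb D). \tag{4.5}$$

We first treat $E$. Lemma 12(a) and the properties of $\iota$ give, for every $p\in X$,
$$d_X(\iota H(w),p)\le\mathbb E_w\,d_X(\iota H(W_\tau),p)+8K. \tag{4.6}$$
Suppose $E(w)>11L$. Let $p$ be the point of $[\iota H(w),F(w)]$ at distance $6L$ from $\iota H(w)$. Let $X'$ be the closure of the component of $X\setminus\{p\}$ containing $\iota H(w)$.

On $\overline{G_S}$ the values of $\iota H$ lie within $5L$ of $\iota H(w)$, and hence in $X'$. Therefore
$$d_X(\iota H,p)+\operatorname{dist}(F,X')\le E\quad\text{on }\overline{G_S},$$
with equality at $w$. Indeed, the left side equals $d_X(\iota H,F)$ if $F\notin X'$, and it is at most $11L$ otherwise. As $\operatorname{dist}(F,X')$ is subharmonic, (4.6) yields
$$E(w)\le\mathbb E_wE(W_\tau)+8K. \tag{4.7}$$
If $E(w)=11L$, this inequality is trivial.

Next we treat $\ell^2$. Lemma 12(a) gives $\mathbb E_w\ell(W_\tau)\ge a-2K$. If $W_\tau\in\mathbb D$, then $|\ell(W_\tau)-a|\ge L$. Expanding the square around $a$, we get
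$$\mathbb E_w\ell(W_\tau)^2\ge a^2-4K\Delta+L^2\,\mathbb P_w(W_\tau\in\mathbb D).$$
Also $\ell(w)^2\le a^2+4K\Delta$. Multiplying by $\lambda$ and adding (4.7) proves (4.5).

**3)** To handle the boundary we use the positive harmonic function
$$\beta(z):=N^{-2}\sum_{k=1}^{2N}\frac{1-|z|^2}{|z-x_k|^2}.$$
It is at most $4$ for $|z|\le1-1/N$. Let $|\zeta|=r_0$, and let $\tau$ be any stopping time not later than the exit from $\mathbb D$. We claim that
$$\mathbb E_\zeta\Psi(W_\tau)\le34L+\beta(\zeta). \tag{4.8}$$
Since $\Psi\le28L+d_X(\iota H,F)$, we only have to bound the expectation of the last term by $6L+\beta(\zeta)$.

Let $p$ be a face adjacent to $\zeta/|\zeta|$, and let $U$ be as in Lemma 12(b). Then $U(\zeta)$ is the sum, over all links, of the harmonic measure of the arc that the link separates from $p$. The point of such an arc nearest to $\zeta$ is an endpoint. Hence
$$U(\zeta)\le C(1-r_0)\sum_k|\zeta-x_k|^{-1},$$
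and the Cauchy–Schwarz inequality gives $U(\zeta)^2\le CN^{-2}\beta(\zeta)$.

If $U(\zeta)>1$, then $\beta(\zeta)\ge2N\ge\operatorname{diam}X$, and (4.8) holds.

If $U(\zeta)\le1$, then Lemma 12(b) gives
$$\mathbb E_\zeta\,d(H(W_\tau),p)\le L+\Delta(1+2K)/L\le4L .$$
Since $d_X(F,\iota p)$ is subharmonic, we also have $\mathbb E_\zeta\,d_X(F(W_\tau),\iota p)\le U(\zeta)+\varepsilon$. So the expectation of $d_X(\iota H,F)(W_\tau)$ is at most $4L+1+2\varepsilon\le6L$. This proves (4.8).

**4)** Let $M:=\sup_{|z|\le r_0}(\Psi-\beta)$, which is finite. Take $w$ and $\tau$ as in step 2), and let $\tau'$ be the hitting time of $\{|z|=r_0\}$. We subtract $\beta(w)=\mathbb E_w\beta(W_{\tau\wedge\tau'})$ from (4.5).

On $\{\tau<\tau'\}$ we have $W_\tau\in\mathbb D$ and $(\Psi-\beta)(W_\tau)\le M$. On $\{\tau'\le\tau\}$ we apply the strong Markov property and (4.8). This gives
$$(\Psi-\beta)(w)\le16K+\max\{M-17K,\ 34L\}.$$
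Taking the supremum over $w$, we find $M\le34L+16K\le42L$. Hence $d_X(\iota H,F)\le42L+4$ for $|z|\le1-1/N$, as required. ∎

## Appendix

*Proof of Lemma 8.* We use a device of Flores and Kleban [FK]. The function $(x_{i+1}-x_i)A$ extends smoothly to $x_i=x_{i+1}$, where it equals the product $A$ for $\mathcal L'$. So it suffices to prove $C^1_{\rm loc}$ convergence of $\hat Z:=(x_{i+1}-x_i)^{2h}Z_{\mathcal L}$. By Theorem B(b), $\hat Z$ is locally uniformly bounded and converges pointwise.

Add the equations of Theorem B(a) for all indices $l\ne i,i+1$. Derivatives in $x_i$ and $x_{i+1}$ occur only through
$$v(x_i)\partial_i+v(x_{i+1})\partial_{i+1},\qquad v(y):=\sum_{l\ne i,i+1}\frac2{y-x_l}.$$
Let $\tilde v$ be the affine function that agrees with $v$ at $x_i$ and $x_{i+1}$. Covariance under translations and dilations gives
$$\sum_k\tilde v(x_k)\,\partial_kZ_{\mathcal L}=-2Nh\,\tilde v'\,Z_{\mathcal L},$$
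and this eliminates the two derivatives.

We obtain a linear elliptic equation for $\hat Z$ in the remaining variables, whose principal part is $\kappa/2$ times the Laplacian. Its coefficients and their derivatives are locally bounded, uniformly as $x_i,x_{i+1}\to\xi$. Interior Schauder estimates give local $C^2$ bounds, and hence convergence in $C^1_{\rm loc}$. ∎

*Proof of Lemma 10.* Let $D$ be the component of $\zeta$ in the complement of all the crosscuts. Choose a real boundary point $s$ of $D$ that lies on no crosscut. For $t<t_\zeta$, the maps $g_t$ extend univalently to a fixed disk around $s$, and $\arg g_t'(s)=0$. By Koebe's distortion theorem there is a point $\zeta_0\in D$ near $s$ with $|\arg g_t'(\zeta_0)|\le1$, for every exploration and all $t<t_\zeta$.

Let $\varphi_t$ map the domain of $g_t$ conformally onto $\mathbb D$, with $\varphi_t(\zeta)=0$ and $\varphi_t'(\zeta)>0$. By Carathéodory's kernel theorem, $\varphi_t$ converges as $t\uparrow t_\zeta$ to the corresponding map $\varphi$ of $D$. Put
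$$\theta(\zeta):=\arg\varphi'(\zeta)-\arg\varphi'(\zeta_0),$$
using a continuous branch in $D$.

We have $\varphi_t=\psi_t\circ g_t$ with a Möbius map $\psi_t:\mathbb H\to\mathbb D$, and $\arg\psi_t'$ varies by at most $2\pi$ on $\mathbb H$. So $\arg g_t'(\zeta)$ differs from $\arg\varphi_t'(\zeta)-\arg\varphi_t'(\zeta_0)$ by at most $2\pi+1<8$. ∎

## References

[BPW] V. Beffara, E. Peltola, H. Wu, *On the uniqueness of global multiple SLEs*, Ann. Probab. 49 (2021).

[BS] C. Böhm, S. Schleißinger, *The Loewner equation for multiple slits, multiply connected domains and branch points*, Ark. Mat. 54 (2016), 339–370.

[CLM] A. Campbell, K. Luh, V. Margarint, *Rate of convergence in multiple SLE using random matrix theory*, preprint (2023).

[dMHS] A. del Monaco, I. Hotta, S. Schleißinger, *Tightness results for infinite-slit limits of the chordal Loewner equation*, arXiv:1608.04084.

[dMS] A. del Monaco, S. Schleißinger, *Multiple SLE and the complex Burgers equation*, Math. Nachr. 289 (2016).

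[Du] J. Dubédat, *SLE and the free field: partition functions and couplings*, J. Amer. Math. Soc. 22 (2009).

[EY] L. Erdős, H.-T. Yau, *Gap universality of generalized Wigner and β-ensembles*, J. Eur. Math. Soc. 17 (2015).

[FK] S. Flores, P. Kleban, *A solution space for a system of null-state partial differential equations: Part 1*, Comm. Math. Phys. 333 (2015).

[Fu] B. Fuglede, *The Dirichlet problem for harmonic maps from Riemannian polyhedra to spaces of upper bounded curvature*, Trans. Amer. Math. Soc. 357 (2005).

[HK] I. Hotta, M. Katori, *Hydrodynamic limit of multiple SLE*, J. Stat. Phys. 171 (2018).

[HS] I. Hotta, S. Schleißinger, *Limits of radial multiple SLE and a Burgers–Loewner differential equation*, J. Theoret. Probab. 34 (2021).

[Ka] W. D. Kaigh, *An invariance principle for random walk conditioned by a late return to zero*, Ann. Probab. 4 (1976).

[KL] M. Kozdron, G. Lawler, *The configurational measure on mutually avoiding SLE paths*, Fields Inst. Commun. 50 (2007).

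[KS] N. Korevaar, R. Schoen, *Sobolev spaces and harmonic maps for metric space targets*, Comm. Anal. Geom. 1 (1993).

[La] G. Lawler, *Conformally Invariant Processes in the Plane*, Amer. Math. Soc., 2005.

[LSW] G. Lawler, O. Schramm, W. Werner, *Values of Brownian intersection exponents I*, Acta Math. 187 (2001).

[MS] J. Miller, S. Sheffield, *Imaginary geometry I: interacting SLEs*, Probab. Theory Related Fields 164 (2016).

[Pi] J. Picard, *Stochastic calculus and martingales on trees*, Ann. Inst. H. Poincaré Probab. Statist. 41 (2005).

[Pr] P. Protter, *Stochastic Integration and Differential Equations*, 2nd ed., Springer, 2004.

[PWa] E. Peltola, Y. Wang, *Large deviations of multichordal SLE₀₊, real rational functions, and zeta-regularized determinants of Laplacians*, J. Eur. Math. Soc. 26 (2024).

[PWu] E. Peltola, H. Wu, *Global and local multiple SLEs for κ ≤ 4 and connection probabilities for level lines of GFF*, Comm. Math. Phys. 366 (2019).

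[RS] S. Rohde, O. Schramm, *Basic properties of SLE*, Ann. of Math. 161 (2005).

[Se] T. Serbinowski, *Boundary regularity of harmonic maps to nonpositively curved metric spaces*, Comm. Anal. Geom. 2 (1994).

[SS] O. Schramm, S. Sheffield, *A contour line of the continuum Gaussian free field*, Probab. Theory Related Fields 157 (2013).

[Wo] M. Wolf, *Harmonic maps from surfaces to ℝ-trees*, Math. Z. 218 (1995).
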